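\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}\newcommand{\fk}{\mathfrak k}
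\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\can}{\omega_{\mathrm{can}}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\rra}{\rightrightarrows}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title{Gluing cotangents and the classification of\\
proper $1$-shifted symplectic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Near each orbit, a proper $1$-shifted symplectic (quasi-symplectic) groupoid
is Morita equivalent to the cotangent groupoid of a compact Lie group. We
determine all the ways in which these local models can be glued. The result is
a classification up to Morita equivalence, with no regularity or connectedness
assumptions. The invariants are an integral affine orbifold with corners, whose
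walls carry roots and coroots, and a class in degree two cohomology. All values
of the invariants occur, and the cohomology group is computed by a topological
exact sequence.

We apply this to simply connected groupoids with compact orbit space. These are
classified by affine Dynkin diagrams, together with positive real levels and a
lattice, and each is Morita equivalent to a twisted conjugation groupoid. In
this sense, twisted group-valued momentum maps are the only simply connected
momentum map theories of compact type with compact orbit space.

\medskip\noindent\textbf{Keywords}: Shifted symplectic structures, cotangent
groupoids, Morita equivalence, momentum maps, root data, gerbes
\end{abstract}

\section*{Preface}

Let $G$ be a compact Lie group. After left trivialization, its cotangent
bundle is the groupoid of the coadjoint action,
\[
  T^{1*}G=(G\times\fg^*\rra\fg^*),
\]
and the canonical symplectic form is multiplicative \cite{CDW}. The symplectic
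manifolds on which this groupoid acts are the Hamiltonian $G$-spaces. The
conjugation groupoid $G\times G\rra G$ also has a multiplicative $2$-form,
closed only up to the Cartan $3$-form. It acts on the spaces with group-valued
momentum map of \cite{AMM}, and twisting the conjugation by an automorphism
gives the variants studied in \cite{BY,Mei,Kn2}.

These are all \emph{$1$-shifted symplectic groupoids}, introduced under other
names in \cite{BCWZ,Xu}. Xu showed that every such groupoid has its own theory
of momentum maps and reduction, and that this theory depends only on its Morita
class. The role of compact groups is played by the \emph{proper} groupoids. To
list the momentum map theories of compact type is therefore to classify proper
$1$-shifted symplectic groupoids up to Morita equivalence.

Cotangents are the standard examples for every shift. They were treated for
stacks in \cite{Cal}. In \cite{Ron}, Ronchi constructs the $2$-cotangent of a
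Lie $2$-groupoid and proposes it as the model for $2$-shifted symplectic
groupoids, with Darboux charts as the guiding analogy. One would then like to
know which shifted symplectic groupoids are assembled from cotangents, and what
data the assembly requires. For shift zero this is the classification of
symplectic manifolds. In this paper we show that for shift one, and proper
groupoids, the question has a complete answer.

The local statement is due to Zung \cite{Zung}: a proper $1$-shifted symplectic
groupoid is locally Morita equivalent to $T^{1*}G$, where $G$ is an isotropy
group. Its orbit space thus looks locally like a Weyl chamber, up to a finite
group. The global theory was developed by Crainic, Fernandes and Mart\'inez
Torres \cite{CFM1,CFM2,CFM3}. In the \emph{regular} case, where the isotropy
Lie algebras are abelian, they describe these groupoids as symplectic gerbes
over integral affine orbifolds and classify them by a Lagrangian
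Dixmier--Douady class \cite{CFM2}. In the general case they construct the
integral affine structure on the orbit space and a Weyl group \cite{CFM3}. We
know of no earlier classification that allows nonabelian isotropy Lie algebras.

Our first invariant is a \emph{root orbifold} $\cB$. This is an orbifold whose
charts are open subsets of Weyl chambers, and whose transition maps are affine
maps preserving the lattice, the roots and the coroots (Definition
\ref{def:root-orbifold}). It carries a sheaf $\cK$ of abelian groups, made of
central Lagrangian bisections. The following is Theorem \ref{thm:main}.

\begin{introthm}\label{intro:main}
Every proper $1$-shifted symplectic groupoid determines a root orbifold $\cB$
and a class $c\in H^2(\cB,\cK)$. Two such groupoids are Morita equivalent if
and only if their pairs $(\cB,c)$ are isomorphic, and every pair occurs.
\end{introthm}

The sheaf $\cK$ has infinite-dimensional stalks, but its higher cohomology is
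topological. Let $\Aff$ be the locally constant sheaf of affine functions with
integral slope, and let $\partial\cB$ be the disjoint union of the walls. In
Theorem \ref{thm:cohomology} we prove the following.

\begin{introthm}\label{intro:cohomology}
For every $i\ge1$ there is an exact sequence
\[
 H^i(\cB,\Aff)\to H^i(\partial\cB,\Z)\to H^i(\cB,\cK)\to
 H^{i+1}(\cB,\Aff)\to H^{i+1}(\partial\cB,\Z).
\]
\end{introthm}

In particular $c$ vanishes when $\cB$ is convex. This gives a global Darboux
theorem: for $G$ connected, $T^{1*}G$ is characterized by its Weyl chamber
(Corollary \ref{cor:convex}). The main application is to compact orbit spaces,
and is proved in Theorem \ref{thm:compact}.

\begin{introthm}\label{intro:compact}
Let $\cG$ be a simply connected proper $1$-shifted symplectic groupoid with
compact orbit space. Then $\cG$ is Morita equivalent to a twisted conjugation
groupoid
\[
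  (K/Z)\times K\rra K,\qquad k\cdot x=k\,x\,\tau(k)^{-1}.
\]
Here $K$ is a compact simply connected Lie group with an invariant inner
product, $\tau$ is a product of diagram automorphisms of its simple factors,
and $Z$ is a central subgroup fixed by $\tau$. The Morita classes correspond
bijectively to the isomorphism classes of triples consisting of a finite
disjoint union of affine Dynkin diagrams, a positive real number for each
component, and a lattice between the coroot and coweight lattices.
\end{introthm}

This applies, for instance, to every compact quasi-symplectic groupoid with
connected source fibers over a simply connected manifold. No global group is
assumed to act: the group $K$ is produced by the theorem. Once compactness or
simple connectedness is dropped, Theorem \ref{intro:main} gives many further
theories. We obtain one for every generalized Cartan matrix, and infinitely
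many with the same orbit space and regular part as the conjugation groupoid of
$U(1)^2\times SU(2)$.

Some of the ideas we use come from related problems. Knop \cite{Kn1,Kn2}
classifies multiplicity free spaces by gluing local models over a polytope. He
uses a sheaf of Lagrangian sections like $\cK$, and proves a vanishing theorem
for it over convex sets. In his work the acting group is given, while here it
is the object to be classified. The description of a quotient stack as a gerbe
banded by centralizers is familiar from \cite{DG}. Our study of polytopes
follows Vinberg's theory of linear reflection groups \cite{Vin}.

We do not classify the root orbifolds with infinite fundamental group, a
problem which contains the classification of integral affine manifolds. We also
do not treat shifts greater than one.

\subsection*{Notation and conventions}

Manifolds are Hausdorff and second countable, and their components may have
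different dimensions. The source and target of a groupoid are $s$ and $t$, and
$hg$ means ``$h$ after $g$''. A groupoid is \emph{proper} if it is Hausdorff
and second countable and $(t,s)$ is a proper map. The coadjoint action is
written $g\mu$. Orbifolds are proper \'etale groupoids up to Morita
equivalence, and need not be effective. Their cohomology is that of equivariant
sheaves.

\section{Background Notions}

In this section we collect the known facts on which the paper relies. We first
recall shifted symplectic groupoids and their local normal form. We then recall
pinnings, which remove the inner automorphisms of a compact group. They will
allow us to choose the transition maps between local models coherently.

\subsection{Shifted symplectic groupoids}

\begin{definition}[\cite{BCWZ,Xu}]
A \textbf{$1$-shifted symplectic groupoid} is a Lie groupoid $\cG\rra M$ with a
multiplicative form $\omega\in\Omega^2(\cG)$ and a closed form
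$\phi\in\Omega^3(M)$ such that $d\omega=s^*\phi-t^*\phi$, and such that
$\omega$ induces at every point of $M$ a quasi-isomorphism from the tangent
complex $A\to TM$ to its shifted dual $T^*M\to A^*$.
\end{definition}

Note that the last condition only involves $\omega$ along the units.

\begin{definition}\label{def:morita}
A \textbf{Morita equivalence} between $\cG_1\rra M_1$ and $\cG_2\rra M_2$ is a
$1$-shifted symplectic groupoid over $M_1\sqcup M_2$, whose restriction to
$M_k$ is $\cG_k$, and in which both $M_1$ and $M_2$ meet every orbit.
\end{definition}

The arrows from $M_1$ to $M_2$, with their $2$-form, are a bibundle in the
sense of \cite{Xu}, and they determine the rest. Two equivalences are composed
by extending them to a groupoid over $M_1\sqcup M_2\sqcup M_3$ and restricting
to $M_1\sqcup M_3$. The isomorphism classes of self-equivalences form the
\textbf{Picard group} $\Pic(\cG)$. Properness is Morita invariant. By
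\cite[\S4]{Xu}, the Morita class is unchanged by pullback along a map which is
transverse to the orbits and meets all of them, and by the gauge
transformations
$(\omega,\phi)\mapsto(\omega+s^*\beta-t^*\beta,\phi+d\beta)$.

We call $\cG$ \textbf{simply connected} if its orbit space is connected and
every $\cG$-equivariant locally constant sheaf on $M$ is constant. This is a
Morita invariant condition, which holds when $M$ is simply connected and the
source fibers are connected.

\begin{example}
The \textbf{$1$-cotangent} $T^{1*}G$ of a Lie group has arrows
$(g,\mu):\mu\to g\mu$. The form $\lambda=\langle\mu,g^{-1}dg\rangle$ is
multiplicative, and $\can=-d\lambda$ is $1$-shifted symplectic with $\phi=0$.
If $g$ and $\mu$ are functions on some manifold, we write $\can(g,\mu)$ for the
pullback of $\can$ along $(g,\mu)$.
\end{example}

\begin{theorem}[\cite{Zung}, see also \cite{CFM1,CFM3}]\label{thm:zung}
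Let $\cG\rra M$ be a proper $1$-shifted symplectic groupoid and let $G$ be the
isotropy group at $x\in M$. There is a submanifold $S\ni x$, transverse to the
orbits, such that a gauge transform of $\cG|_S$ is isomorphic to the
restriction of $T^{1*}G$ to an invariant open neighborhood of $0\in\fg^*$.
\end{theorem}

\subsection{Pinned groups and slices}

Let $G$ be compact and connected, with maximal torus $T=\ft/\Lambda$ and a set
$\Pi\subset\Lambda^*$ of simple roots. The coroot of $a\in\Pi$ is
$a^\vee\in\Lambda$. The lattice, the simple roots and their coroots form the
\textbf{based root datum}. A \textbf{pinning} consists of $T$, $\Pi$ and a
choice of a root homomorphism $SU(2)\to G$ for each $a\in\Pi$. We use the
following facts \cite[\S4]{Bou}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Every based root datum comes from a pinned group. Every
isomorphism of based root data lifts to a unique isomorphism of pinned groups.
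\item\label{P2} Every isomorphism between pinned groups can be made to preserve
the pinnings by composing it with an inner automorphism. An inner automorphism
which preserves the pinning is the identity.
\end{enumerate}

We identify $\ft^*$ with $(\fg^*)^T$. Each coadjoint orbit meets the chamber
\[
  C=\{\xi\in\ft^*\mid\langle\xi,a^\vee\rangle\ge0\text{ for all }a\in\Pi\}
\]
exactly once. The stabilizer $G_\xi$ of $\xi\in C$ is connected. It has maximal
torus $T$ and simple roots
$\Pi_\xi=\{a\in\Pi\mid\langle\xi,a^\vee\rangle=0\}$, so it inherits a pinning.
We embed $\fg_\xi^*$ in $\fg^*$ using the $T$-invariant complement of
$\fg_\xi$. Then $\can$ restricts to the canonical form of $T^{1*}G_\xi$.

Call an open neighborhood $O$ of $\xi$ in $C$ \textbf{small} if
$\Pi_\eta\subset\Pi_\xi$ for all $\eta\in O$. The set $Y=G_\xi O$ is then open
in $\fg_\xi^*$, and
\begin{equation}\label{eq:slice}
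  G\times_{G_\xi}Y\longrightarrow\fg^*,\qquad[g,\mu]\longmapsto g\mu,
\end{equation}
is an open embedding \cite{GS}. We call $Y$ a \textbf{slice} at $\xi$. Slices
form a basis of neighborhoods of $\xi$ in $\fg_\xi^*$, and germs at $\xi$ will
always be represented on slices.

\section{Root orbifolds}

In this section we introduce the invariants. We define root orbifolds and the
sheaf $\cK$, compute the cohomology of $\cK$, and describe its degree two
classes by extensions of \'etale groupoids.

\subsection{Root germs}

\begin{definition}
Let $G$ and $G'$ be pinned groups, $\xi\in C$ and $\xi'\in C'$. A \textbf{root
germ} $e:\xi\to\xi'$ is an affine isomorphism $\ft^*\to\ft'^*$ with
$e(\xi)=\xi'$, whose linear part is an isomorphism from the based root datum of
$G_\xi$ to that of $G'_{\xi'}$.
\end{definition}

A root germ matches the functions $\langle\cdot,a^\vee\rangle$, $a\in\Pi_\xi$,
with the corresponding functions at $\xi'$. So it maps a small neighborhood of
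$\xi$ onto a small neighborhood of $\xi'$, and it defines a root germ
$e_\eta:\eta\to e(\eta)$ at every nearby $\eta\in C$. Let
$\theta_e:G_\xi\to G'_{\xi'}$ be the pinned isomorphism given by \ref{P1}, and
set
\[
  \hat e:\fg_\xi^*\to\fg'^*_{\xi'},\qquad
  \hat e(\mu)=\xi'+(\theta_e^{-1})^*(\mu-\xi).
\]

\begin{lemma}\label{lem:germs}
The pair $(\theta_e,\hat e)$ is an isomorphism of symplectic groupoids
$T^{1*}G_\xi\to T^{1*}G'_{\xi'}$, and $\hat e$ extends $e$. This construction
is compatible with composition. For $\eta$ near $\xi$, the pair attached to
$e_\eta$ is the restriction of $(\theta_e,\hat e)$.
\end{lemma}

\begin{proof}
Since $\xi$ and $\xi'$ are fixed by their stabilizers, $\hat e$ is equivariant
along $\theta_e$. The pullback of $\lambda$ is
$\lambda+\langle\zeta,g^{-1}dg\rangle$, where $\zeta=\theta_e^*\xi'-\xi$. This
covector is invariant, so it vanishes on commutators and the extra term is
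closed. On $\ft^*$, the map $(\theta_e^{-1})^*$ is the linear part of $e$.
Finally, $\theta_{e'}\theta_e$ and $\theta_e|_{G_\eta}$ preserve pinnings, so
the last two claims follow from the uniqueness in \ref{P1}.
\end{proof}

\begin{definition}\label{def:root-orbifold}
A \textbf{root manifold} is a Hausdorff second countable space $E$ with an
atlas of open subsets of chambers of pinned groups, whose transition maps are
locally root germs. A \textbf{root orbifold} $\cB$ is presented by a proper
\'etale groupoid $\cE\rra E$ over a root manifold, whose local bisections act
by root germs. Isomorphisms of root orbifolds are Morita equivalences, defined
as in Definition \ref{def:morita} within this class of groupoids.
\end{definition}

Thus $E$ is a manifold with corners, with a flat connection and a parallel
lattice $\Lambda\subset T^*E$. Each local wall carries a parallel transverse
vector $a$, and an affine defining function $h_a\ge0$ with $dh_a=a^\vee$. We
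put
\[
  \partial E=\{(\xi,a)\mid\xi\in E,\ a\in\Pi_\xi\},
\]
topologized as the disjoint union of the walls in each chart. The groupoid
$\cE$ acts on $\partial E$, which defines $\partial\cB$. The projection
$\iota:\partial E\to E$ is proper with finite fibers.

\subsection{The central sheaf}

\begin{definition}
Let $\xi\in C$ and $L=G_\xi$. We denote by $\cK_\xi$ the set of germs at $\xi$
of smooth maps $\kappa:\fl^*\to L$ such that
\[
  \kappa(l\mu)=l\,\kappa(\mu)\,l^{-1}\quad\text{for all }l\in L,
  \qquad\can(\kappa(\mu),\mu)=0.
\]
\end{definition}

The element $\kappa(\mu)$ commutes with the stabilizer $L_\mu$, which contains
a maximal torus. Hence it lies in the center of $L_\mu$. By multiplicativity of
$\can$, it follows that $\cK_\xi$ is an abelian group under pointwise
multiplication. A representative on a slice $LO$ is determined by its
restriction $O\to T$, and it restricts to an element of $\cK_\eta$ for every
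$\eta\in O$. A root germ acts by
$\kappa\mapsto\theta_e\circ\kappa\circ\hat e^{-1}$. We obtain a sheaf $\cK$ on
every root orbifold, which we call the \textbf{central sheaf}. It is a subsheaf
of the sheaf of sections of $T^*E/\Lambda$.

\begin{lemma}\label{lem:central}
The elements of $\cK_\xi$ are exactly the germs $z\exp(df)$, where $z$ is in
the center of $L$ and $f$ is an $L$-invariant smooth function near
$\xi\in\fl^*$.
\end{lemma}

\begin{proof}
Let $z$ be central and let $X$ be an equivariant map from a slice to $\fl$.
Then $X(\mu)$ is fixed by $L_\mu$, so it lies in $\fl_\mu$ and
$\mu\circ\ad X(\mu)=0$. For $\kappa=z\exp X$ we get
\[
 \lambda(\kappa(\mu),\mu)
 =\Big\langle\mu,\frac{1-e^{-\ad X}}{\ad X}\,dX\Big\rangle
 =\langle\mu,dX\rangle .
\]
Therefore $\can(\kappa(\mu),\mu)=d\langle d\mu,X\rangle$. This vanishes if and
only if $X=df$ on a ball around $\xi$, and $f$ can be taken invariant by
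averaging. It remains to note that every $\kappa\in\cK_\xi$ has the form
$z\exp X$. Indeed, $z=\kappa(\xi)$ is central, and $\exp$ is an equivariant
diffeomorphism near $0$.
\end{proof}

Let $\Aff$ be the sheaf of locally affine real functions on $E$ whose
differential lies in $\Lambda$. It is locally constant.

\begin{theorem}\label{thm:cohomology}
For every root orbifold $\cB$ and every $i\ge1$ there is an exact sequence
\[
 H^i(\cB,\Aff)\to H^i(\partial\cB,\Z)\to H^i(\cB,\cK)\to
 H^{i+1}(\cB,\Aff)\to H^{i+1}(\partial\cB,\Z).
\]
The first and last maps are induced by differentiation along the roots.
\end{theorem}

\begin{proof}
Let $\cO$ be the sheaf of functions on $E$ which, near each $\xi$, are
restrictions of $G_\xi$-invariant smooth functions $f$ on $\fg_\xi^*$. For
$\eta\in C$ near $\xi$, the element $df(\eta)$ is central in $\fg_\eta$. So it
lies in $\ft$, it equals the differential of $f|_C$, and it is annihilated by
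every $a\in\Pi_\eta$.

Let $\cF$ be the sheaf of functions which near each $\xi$ have the form $f+u$,
where $f\in\cO_\xi$ and $u$ is affine with $\langle a,du\rangle\in\Z$ for all
$a\in\Pi_\xi$. We claim that there are exact sequences of equivariant sheaves
\[
 0\to\Aff\to\cF\xrightarrow{\ \exp\circ d\ }\cK\to0,
 \qquad
 0\to\cO\to\cF\xrightarrow{\ \nu\ }\iota_*\Z\to0,
\]
where $\nu$ takes the derivative along $a$ on the wall of $a$, so that
$\nu(f+u)=(\langle a,du\rangle)_{a\in\Pi_\xi}$.

The center of $G_\xi$ consists of the elements $\exp X$ with $X\in\ft$ and
$\langle a,X\rangle\in\Z$ for all $a\in\Pi_\xi$. So $\exp\circ d$ maps $\cF$
onto $\cK$ by Lemma \ref{lem:central}. Its kernel consists of the functions
whose differential takes values in $\Lambda$, which is $\Aff$. The map $\nu$ is
onto because simple roots are linearly independent. If $\nu(f+u)=0$, then $du$
is central in $\fg_\xi$, so $u$ extends to an invariant affine function and
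$f+u\in\cO_\xi$. This proves the claim.

The sheaf $\cO$ is acyclic. Indeed, the isotropy groups of $\cB$ are finite and
$\cO$ is a sheaf of real vector spaces, so its higher direct images on the
orbit space vanish. Its direct image is fine, because invariant bump functions
on slices can be averaged over the isotropy groups. Since $\iota_*$ is exact,
the second sequence gives $H^i(\cB,\cF)\cong H^i(\partial\cB,\Z)$ for $i\ge1$.
We conclude by inserting this in the long exact sequence of the first.
\end{proof}

\subsection{Extensions and gerbes}

We regard $\cK$ as a bundle of groups over $E$, with its \'etal\'e topology.

\begin{definition}\label{def:extension}
A \textbf{root extension} over a root manifold $E$ is an \'etale topological
groupoid $\Gamma\rra E$, whose local bisections act by root germs, containing
$\cK$ as an open subgroupoid, such that:
\begin{enumerate}[label=(\roman*)]
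\item conjugation by $\gamma\in\Gamma$ acts on $\cK$ as the root germ of
$\gamma$ does;
\item the \'etale groupoid $\cE=\Gamma/\cK$ is proper.
\end{enumerate}
Morita equivalences are defined as in Definition \ref{def:morita}, by root
extensions over $E_1\sqcup E_2$.
\end{definition}

We write $\theta_\gamma$ for the pinned isomorphism attached to the root germ
of $\gamma$. The quotient stack of $\Gamma$ is a gerbe with band $\cK$ over the
root orbifold presented by $\cE$. Conversely, any such gerbe has objects over
the members of a countable cover of $E$ by charts, and the germs of arrows
between these objects form a root extension. Gerbes with abelian band $\cK$ are
classified by $H^2(\cK)$, and their self-equivalences by $H^1(\cK)$
\cite{Gir}. For the language of groupoid extensions see \cite{Moe}. In our
setting this classification reads as follows.

\begin{proposition}\label{prop:giraud}
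Morita classes of root extensions correspond bijectively to isomorphism classes
of pairs $(\cB,c)$, with $\cB$ a root orbifold and $c\in H^2(\cB,\cK)$. Each
class has a representative whose base is a countable disjoint union of charts.
If $\cB=B$ is a root manifold, the group of isomorphism classes of
self-equivalences is an extension of
$\Aut(B,c)=\{f\in\Aut(B)\mid f^*c=c\}$ by $H^1(B,\cK)$.
\end{proposition}

\section{The classification}

In this section we show that proper $1$-shifted symplectic groupoids and root
extensions are equivalent data. We first replace a groupoid by one whose base
is a union of cotangent charts. From such a groupoid we extract a root
extension, made of Lagrangian bisections which respect the pinnings. We then
give the inverse construction and deduce Theorem \ref{intro:main}.

Throughout, $(G_i)$ is a countable family of pinned groups, $V_i\subset C_i$
are open subsets of their chambers, and
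\[
 E=\coprod_iV_i,\qquad U=\coprod_iG_iV_i,\qquad
 \cN=\coprod_iT^{1*}G_i|_{G_iV_i}\rra U .
\]
For $\xi\in V_i$ we write $G_\xi$ for its stabilizer in $G_i$. When multiplying
by an arrow $(g,\mu)$ of $\cN$ we often write just $g$, since $\mu$ is
determined by composability.

\subsection{Charted groupoids}

\begin{definition}
A \textbf{charted groupoid} is a proper Lie groupoid $\cH\rra U$ with a closed
multiplicative $2$-form $\omega$, which contains $(\cN,\can)$ as an open
subgroupoid.
\end{definition}

A charted groupoid is $1$-shifted symplectic with $\phi=0$, since it agrees
with $\cN$ near the units.

\begin{lemma}\label{lem:charted}
Every proper $1$-shifted symplectic groupoid is Morita equivalent to a charted
groupoid.
\end{lemma}

\begin{proof}
Choose countably many submanifolds $S_i$ as in Theorem \ref{thm:zung} which
together meet every orbit. Pull the groupoid back to $\coprod S_i$ and apply
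the gauge transformations of that theorem. Now $\phi=0$, and the restriction to
$S_i$ is the restriction of the cotangent of a compact group. Let $G_i$ be the
identity component of this group, with any pinning, and let $V_i=S_i\cap C_i$.
\end{proof}

\subsection{The root extension of a charted groupoid}

\begin{definition}\label{def:pinned}
Let $\cH$ be a charted groupoid and $\xi,\xi'\in E$. A \textbf{pinned
bisection} from $\xi$ to $\xi'$ is a germ at $\xi$ of a smooth map
$\sigma:\fg_\xi^*\to\cH$ such that, for some root germ $e:\xi\to\xi'$,
\begin{equation}\label{eq:pinned}
 s\sigma=\mathrm{id},\qquad t\sigma=\hat e,\qquad\sigma^*\omega=0,\qquad
 \sigma(l\mu)=\theta_e(l)\,\sigma(\mu)\,l^{-1}\quad(l\in G_\xi).
\end{equation}
We denote the set of pinned bisections by $\Gamma(\cH)$.
\end{definition}

The germ $e$ is determined by $\sigma$. By Lemma \ref{lem:germs} and the
multiplicativity of $\omega$, the product
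$(\sigma'\sigma)(\mu)=\sigma'(\hat e\mu)\sigma(\mu)$ makes $\Gamma(\cH)$ a
groupoid over $E$. A representative of $\sigma$ on a slice $G_\xi O$ restricts
to a pinned bisection at each $\eta\in O$, again by Lemma \ref{lem:germs}.
Taking these families as basic open sets makes $\Gamma(\cH)$ \'etale, and its
local bisections act by root germs.

\begin{lemma}\label{lem:kernel}
The pinned bisections $\sigma$ at $\xi$ with $\sigma(\xi)\in\cN$ are exactly
the germs $\mu\mapsto(\kappa(\mu),\mu)$ with $\kappa\in\cK_\xi$. The resulting
open embedding $\cK\subset\Gamma(\cH)$ satisfies condition \textup{(i)} of
Definition \ref{def:extension}.
\end{lemma}

\begin{proof}
These germs satisfy \eqref{eq:pinned} with $e=\mathrm{id}$. Conversely, suppose
that $\sigma(\xi)=(l_0,\xi)\in\cN$. Then $\xi'=l_0\xi$ lies in the same chamber
as $\xi$, so $\xi'=\xi$ and $l_0\in G_\xi$. Setting $\mu=\xi$ in
\eqref{eq:pinned} shows that $\theta_e$ is conjugation by $l_0$. By \ref{P2},
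$e$ is the identity. As $\cN$ is open, $\sigma(\mu)=(\kappa(\mu),\mu)$ near
$\xi$, where $\kappa(\mu)$ fixes $\mu$ and hence lies in $G_\xi$ by
\eqref{eq:slice}. Now \eqref{eq:pinned} says that $\kappa\in\cK_\xi$.

For any pinned bisection $\sigma$ and any $\kappa\in\cK_\xi$, take
$l=\kappa(\mu)$ in \eqref{eq:pinned}. This gives
$\sigma(\mu)\kappa(\mu)\sigma(\mu)^{-1}=\theta_e(\kappa(\mu))$, which is
condition (i).
\end{proof}

The next lemma says that all transition maps between cotangent charts can be
straightened.

\begin{lemma}\label{lem:straighten}
Every arrow of $\cH$ has the form $g'\sigma(\xi)g^{-1}$, where $\sigma$ is a
pinned bisection at some $\xi\in E$ and $g,g'$ are arrows of $\cN$.
\end{lemma}

\begin{proof}
After multiplying by arrows of $\cN$, we may assume that our arrow $h$ goes
from $\xi\in V_i$ to $\xi'\in V_j$. Put $L=G_\xi$ and $L'=G_{\xi'}$. These are
connected and open in the isotropy groups of $\cH$, so they are the identity
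components. Hence $\theta(l)=hlh^{-1}$ is an isomorphism $L\to L'$. By
\ref{P2}, after replacing $h$ by $hl_0$ for a suitable $l_0\in L$, it preserves
the pinnings. So $\theta=\theta_e$ for a root germ $e:\xi\to\xi'$.

Let $Y$ and $Y'$ be slices at $\xi$ and $\xi'$, and let
$P=s^{-1}(Y)\cap t^{-1}(Y')$. Slices are transverse to the orbits, so $P$ is a
submanifold and $s:P\to Y$ is a submersion. Near $h$, the dimension of $\cH$ is
$\dim G_i+\dim G_j$, so $\dim P=\dim L+\dim L'=2\dim L$. The groups $L'$ and
$L$ act on $P$ by left and right multiplication. By multiplicativity, these
actions preserve $\omega$, and their generating vector fields satisfy
\begin{equation}\label{eq:moment}
 \omega(X'_P,\cdot)=d\langle t,X'\rangle,\qquad
 \omega(X_P,\cdot)=d\langle s,X\rangle
 \qquad(X'\in\fl',\ X\in\fl).
\end{equation}
The orbit of $h$ under $L'\times L$ is $hL$. It is isotropic because $s$ is
constant on it, and its tangent space is $\ker(ds|_{TP})$ for dimension
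reasons. By \eqref{eq:moment}, $\omega$ pairs this tangent space perfectly with
the normal space. So $\omega|_P$ is symplectic near $hL$, and $hL$ is
Lagrangian.

Now consider $P_0=L\times\fl^*$ with the form $\can$. Let $L$ act by right
multiplication, and let $L'$ act by left multiplication through $\theta^{-1}$.
Then \eqref{eq:moment} holds for $s_0(l,\mu)=\mu$ and
$t_0(l,\mu)=\hat e(l\mu)$. The map $(l,\xi)\mapsto hl$ is an equivariant
diffeomorphism between the Lagrangian submanifolds $L\times\{\xi\}$ and $hL$.
By the equivariant Lagrangian neighborhood theorem \cite{Wei,GS}, it extends to
an $(L'\times L)$-equivariant symplectomorphism $\Phi$ between connected
invariant neighborhoods. By \eqref{eq:moment}, $s\Phi-s_0$ and $t\Phi-t_0$ are
constant. They vanish on $L\times\{\xi\}$, so they vanish identically.

Set $\sigma(\mu)=\Phi(1,\mu)$. The first three conditions in \eqref{eq:pinned}
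follow at once. The last one holds because $\sigma(l\mu)\,l$ and
$\theta(l)\,\sigma(\mu)$ both equal $\Phi(l,\mu)$. Finally, $\sigma(\xi)=h$.
\end{proof}

\subsection{The charted groupoid of a root extension}

Let $\Gamma\rra E$ satisfy Definition \ref{def:extension}, except possibly for
condition (ii), and let $\cE=\Gamma/\cK$.

\begin{definition}\label{def:H}
The set $\cH(\Gamma)$ consists of the classes $[g',\gamma,g]$, where
$\gamma\in\Gamma$ goes from $\xi\in V_i$ to $\xi'\in V_j$, $g\in G_i$ and
$g'\in G_j$, subject to the relations
\begin{equation}\label{eq:relations}
 [g'\theta_\gamma(l),\gamma,gl]=[g',\gamma,g],\qquad
 [g',\gamma\kappa,g]=[g',\gamma,g\,\kappa(\xi)^{-1}],
\end{equation}
for $l\in G_\xi$ and $\kappa\in\cK_\xi$. The class $[g',\gamma,g]$ is an arrow
from $g\xi$ to $g'\xi'$, and the product is
\begin{equation}\label{eq:product}
 [g'',\gamma',g']\,[g',\gamma,g]=[g'',\gamma'\gamma,g].
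\end{equation}
\end{definition}

Since $\kappa(\xi)$ is central in $G_\xi$, the two relations come from
commuting group actions. There is a projection $q:\cH(\Gamma)\to\cE$, and a
choice of lift $\gamma$ identifies its fiber over $\gamma\cK$ with
$(G_j\times G_i)/G_\xi$.

\begin{proposition}\label{prop:H}
The set $\cH(\Gamma)$ is a Lie groupoid over $U$, possibly not Hausdorff or not
second countable. It has a closed multiplicative $2$-form and contains
$(\cN,\can)$ as an open subgroupoid. It is proper, and hence charted, if and
only if $\cE$ is proper.
\end{proposition}

\begin{proof}
\emph{The groupoid structure.} By the first relation, any composable pair has
representatives as in \eqref{eq:product}. The product does not depend on the
choice of $g'$ because $\theta_{\gamma'\gamma}=\theta_{\gamma'}\theta_\gamma$.
It does not depend on the choice of $\gamma$ by the second relation. For
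$\gamma'$ we use the equivalent form
$[g'',\kappa\gamma',g']=[g''\kappa(\xi''),\gamma',g']$ of that relation, where
$\xi''=t(\gamma')$, which follows from condition (i). Associativity is clear.
The units are $[g,1_\xi,g]$ and the inverses are $[g,\gamma^{-1},g']$.

\emph{Charts.} Let $\gamma:O\to\Gamma$ be a local bisection on a sufficiently
small neighborhood of $\xi\in V_i$, acting by the root germ $e:\xi\to\xi'$,
with $\xi'\in V_j$. Put $L=G_\xi$, $Y=LO$ and $\theta=\theta_e$. Let $k\in L$
act on $G_j\times G_i\times Y$ by
\begin{equation}\label{eq:action}
 (g',g,\mu)\longmapsto(g'\theta(k)^{-1},gk^{-1},k\mu).
\end{equation}
This action is free. Define
\[
 c_\gamma:(G_j\times G_i\times Y)/L\to\cH(\Gamma),\qquad
 c_\gamma(g',g,l\eta)=[g'\theta(l),\gamma(\eta),gl]
 \quad(l\in L,\ \eta\in O).
\]
This is well defined because $\theta|_{G_\eta}=\theta_{\gamma(\eta)}$. It is a
bijection onto the preimage under $q$ of the image of $\gamma(O)$ in $\cE$,
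since over each $\eta$ both sides are $(G_j\times G_i)/G_\eta$. On
$G_j\times G_i\times Y$ consider the closed form
\begin{equation}\label{eq:form}
 \omega_\gamma=\can(g',\hat e\mu)-\can(g,\mu).
\end{equation}
Substitute \eqref{eq:action}, with $k$ regarded as a variable. By
multiplicativity, $\omega_\gamma$ changes by
$\can(k,\mu)-\can(\theta(k),\hat e\mu)$, which is zero by Lemma
\ref{lem:germs}. So $\omega_\gamma$ descends to the quotient.

\emph{Transition maps.} Near any point of an overlap, two charts are related by
changes of the following two kinds. First, we may move the center from $\xi$ to
$\eta\in O$. The inclusion in $Y$ of a slice $Y_\eta$ at $\eta$ induces an open
embedding
\[
 (G_j\times G_i\times Y_\eta)/G_\eta\longrightarrow(G_j\times G_i\times Y)/L,
\]
by \eqref{eq:slice} applied to $L$. It is compatible with the charts and with
\eqref{eq:form}, by Lemma \ref{lem:germs}. Second, we may keep the center and
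replace $\gamma$ by $\gamma\kappa$, with $\kappa\in\cK_\xi$. By
\eqref{eq:relations} and the equivariance of $\kappa$,
\begin{equation}\label{eq:change}
 c_{\gamma\kappa}(g',g,\mu)=c_\gamma(g',g\,\kappa(\mu)^{-1},\mu).
\end{equation}
This is a diffeomorphism, and it changes \eqref{eq:form} by
$\can(\kappa(\mu),\mu)=0$. We have thus defined a smooth structure and a closed
$2$-form $\omega$ on $\cH(\Gamma)$.

\emph{Structure maps.} In a chart, $s=g\mu$ and $t=g'\hat e(\mu)$. These are
submersions by \eqref{eq:slice}. The product is given by
\begin{equation}\label{eq:chart-product}
 c_{\gamma'}(g'',g',\hat e\mu)\;c_\gamma(g',g,\mu)
 =c_{\gamma'\gamma}(g'',g,\mu).
\end{equation}
The variables $(g'',g',g,\mu)$ parametrize an open set of composable pairs by a
submersion, again by \eqref{eq:slice}. So the product is smooth. The form
$\omega$ is multiplicative because the two terms $\can(g',\hat e\mu)$ cancel.
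Inversion and the unit map are smooth in these charts as well. For the unit
bisection, $(g',g,\mu)\mapsto(g',\mu)(g,\mu)^{-1}$ identifies the chart with an
open subset of $\cN$, and \eqref{eq:form} with $\can$. This gives the embedding
of $\cN$.

\emph{Properness.} The compact group $G_j\times G_i$ acts on the arrows from
$G_iV_i$ to $G_jV_j$, and the charts show that $q$ is the orbit map of this
action. Two points with the same image under $q$ lie in a common chart. Hence
$\cH(\Gamma)$ is Hausdorff and second countable if and only if $\cE$ is. In
that case $q$ and the orbit map $U\to E$ are proper and surjective, so $(t,s)$
is proper for $\cH(\Gamma)$ if and only if it is proper for $\cE$.
\end{proof}

\subsection{Equivalence of the two descriptions}

Isomorphisms of charted groupoids over $U$ are required to preserve $\omega$
and to be the identity on $\cN$. Isomorphisms of root extensions over $E$ are
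required to be the identity on $\cK$.

\begin{proposition}\label{prop:equivalence}
The constructions $\cH\mapsto\Gamma(\cH)$ and $\Gamma\mapsto\cH(\Gamma)$ are
inverse equivalences between charted groupoids over $U$ and root extensions
over $E$. They commute with restriction to a subfamily of the charts.
\end{proposition}

\begin{proof}
Both constructions are functorial and commute with restriction by their
definitions. Let $\cH$ be charted. By Lemma \ref{lem:kernel} we can form
$\cH(\Gamma(\cH))$, and we define
\[
 \mathrm{ev}:\cH(\Gamma(\cH))\to\cH,\qquad
 [g',\sigma,g]\longmapsto g'\sigma(\xi)g^{-1}.
\]
By \eqref{eq:pinned} this respects \eqref{eq:relations}. It is a groupoid
morphism which is the identity on $\cN$. In a chart it is
$(g',g,\mu)\mapsto g'\sigma(\mu)g^{-1}$, so it is smooth. Since $\omega$ is
multiplicative and $\sigma^*\omega=0$, it pulls $\omega$ back to
\eqref{eq:form}. It is a local diffeomorphism near the units, and hence
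everywhere by right translation.

It is surjective by Lemma \ref{lem:straighten}. If $g'\sigma(\xi)g^{-1}$ is a
unit, then $\sigma(\xi)\in\cN$, so $\sigma\in\cK$ by Lemma \ref{lem:kernel}.
Then $[g',\sigma,g]$ lies in $\cN$ and is itself a unit. So $\mathrm{ev}$ is
injective, and hence an isomorphism. By Proposition \ref{prop:H}, the quotient
$\Gamma(\cH)/\cK$ is proper, so $\Gamma(\cH)$ is a root extension.

Conversely, let $\Gamma$ be a root extension. For $\gamma\in\Gamma$, extended
to a local bisection, the germ $\sigma_\gamma=c_\gamma(1,1,\cdot)$ satisfies
\eqref{eq:pinned} by \eqref{eq:action} and \eqref{eq:form}. The map
$\gamma\mapsto\sigma_\gamma$ is a continuous morphism
$\Gamma\to\Gamma(\cH(\Gamma))$ by \eqref{eq:chart-product}, and it is the
identity on $\cK$ by \eqref{eq:change}. If $\sigma_\gamma$ is a unit, then
$q(\sigma_\gamma(\xi))$ is a unit, so $\gamma\in\cK$ and $\gamma=1$. If
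$\sigma$ is any pinned bisection, write $\sigma(\xi)=[g',\gamma,g]$. Then
$\sigma_\gamma^{-1}\sigma$ takes a value in $\cN$ at $\xi$, so it lies in $\cK$
by Lemma \ref{lem:kernel}. Our morphism is therefore bijective, and it is an
isomorphism because both groupoids are \'etale.
\end{proof}

\begin{theorem}\label{thm:main}
Morita classes of proper $1$-shifted symplectic groupoids $\cG$ correspond
bijectively to isomorphism classes of pairs $(\cB,c)$, where $\cB$ is a root
orbifold and $c\in H^2(\cB,\cK)$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cG$ and $\cB$ have the same orbit space. The isotropy group of $\cG$
over $\xi$ has identity component $G_\xi$, and its group of components is the
isotropy group of $\cB$ at $\xi$.
\item If the isotropy groups of $\cG$ are connected, then $\cB$ is a root
manifold $B$, and there is an exact sequence
\[
 1\to H^1(B,\cK)\to\Pic(\cG)\to\Aut(B,c)\to1 .
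\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:charted} it suffices to consider charted groupoids. A Morita
equivalence between charted groupoids over $U_1$ and $U_2$ is itself a charted
groupoid over $U_1\sqcup U_2$: it is proper, it has $\phi=0$, and it contains
$\cN_1\sqcup\cN_2$. By Proposition \ref{prop:equivalence} it corresponds to a
root extension over $E_1\sqcup E_2$, which restricts to the root extensions of
the two groupoids. The orbit spaces of $\cH(\Gamma)$ and $\Gamma$ agree, so
$U_k$ meets every orbit if and only if $E_k$ does.

Hence Morita equivalences on the two sides correspond bijectively, up to
isomorphism. The same argument over $U_1\sqcup U_2\sqcup U_3$ shows that this
correspondence respects composition. The classification now follows from
Proposition \ref{prop:giraud}. For (i), Definition \ref{def:H} gives an exact
sequence $1\to G_\xi\to\cH(\Gamma)_\xi\to\cE_\xi\to1$ of isotropy groups. A
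proper \'etale groupoid with trivial isotropy is equivalent to its orbit space,
so (ii) follows from (i) and Proposition \ref{prop:giraud}.
\end{proof}

\begin{remark}
The groupoid $\cG$ is regular exactly when $\partial\cB$ is empty. In that case
$\cK$ is the sheaf of Lagrangian sections of $T^*\cB/\Lambda$, and Theorem
\ref{thm:main} reduces to the classification of symplectic gerbes in
\cite{CFM2}.
\end{remark}

\section{Convex and compact orbit spaces}

In this section we apply the classification. We first show that a convex root
manifold determines its groupoid. We then classify the compact convex root
manifolds and realize them by twisted conjugation, which proves Theorem
\ref{intro:compact}. We close with some further examples.

\subsection{A global Darboux theorem}

We call a root manifold \textbf{convex} if it is affinely isomorphic to a
convex subset of $\R^n$.

\begin{corollary}\label{cor:convex}
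Every convex root manifold $B$ is the root orbifold of exactly one Morita class
of proper $1$-shifted symplectic groupoids, and the Picard group of this class
is $\Aut(B)$. In particular, let $G$ be a compact connected Lie group. A proper
$1$-shifted symplectic groupoid is Morita equivalent to $T^{1*}G$ if and only
if its root orbifold is isomorphic to the Weyl chamber of $G$.
\end{corollary}

\begin{proof}
Each component of $\partial B$ is the intersection of $B$ with a supporting
hyperplane, so it is convex. Thus $B$ and the components of $\partial B$ are
contractible. Theorem \ref{thm:cohomology} gives $H^1(B,\cK)=H^2(B,\cK)=0$, and
we apply Theorem \ref{thm:main}.
\end{proof}

For $G$ semisimple and simply connected we get $\Pic(T^{1*}G)=\Out(G)$, in
agreement with \cite{BF}.

\subsection{Root polytopes}

We use the following facts from \cite[Ch.~4]{Kac}. An indecomposable
generalized Cartan matrix is of affine type if and only if it has a left null
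vector with positive entries. In that case it has corank one, and its proper
principal submatrices are of finite type. Matrices of finite type are
nonsingular.

\begin{example}\label{ex:alcove}
Let $A=(A_{ij})$ be an $N\times N$ direct sum of $m$ affine Cartan matrices,
with index sets $I_1,\dots,I_m$. Let $(c_i)_{i\in I_k}$ be the primitive
positive integral left null vector of the $k$-th block. Given \textbf{levels}
$\ell_1,\dots,\ell_m>0$, consider the product of simplices
\[
 B=\Big\{y\in\R_{\ge0}^N\ \Big|\ \sum_{i\in I_k}c_iy_i=\ell_k
 \text{ for all }k\Big\}.
\]
Put $h_i=y_i$ and $a_i^\vee=dh_i$, and let $a_j$ be the $j$-th column of $A$.
In the cotangent space of $B$ we have the coroot and coweight lattices
\[
 Q^\vee=\sum_i\Z a_i^\vee\quad\subset\quad
 P^\vee=\{X\mid\langle a_j,X\rangle\in\Z\text{ for all }j\}.
\]
Each lattice $\Lambda$ between them makes $B$ a root manifold
$B(A,\ell,\Lambda)$. Its isomorphisms are the bijections of index sets which
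preserve $A$, $\ell$ and $\Lambda$.
\end{example}

\begin{proposition}\label{prop:polytope}
Every compact convex root manifold is isomorphic to some $B(A,\ell,\Lambda)$.
\end{proposition}

\begin{proof}
Such a root manifold is a simple polytope $B\subset\R^n$ with a constant
lattice $\Lambda$. Each facet $F_i$, $1\le i\le N$, has a defining function
$h_i$ and a root $a_i$. Put $A_{ij}=dh_i(a_j)\in\Z$, so that $A_{ii}=2$. If
$F_i$ meets $F_j$ and $i\neq j$, then $A_{ij}$ and $A_{ji}$ are entries of the
Cartan matrix of a compact group. So they are nonpositive and vanish together.

For disjoint facets there is no local constraint. Fix $j$ and consider the
projection $\pi(x)=x-\tfrac12h_j(x)a_j$ onto the hyperplane $h_j=0$. It
satisfies
\begin{equation}\label{eq:projection}
 h_i(\pi(x))=h_i(x)-\tfrac12A_{ij}h_j(x).
\end{equation}
For $x\in B$, this is nonnegative whenever $F_i$ meets $F_j$. These
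inequalities define $F_j$ inside its hyperplane, so $\pi(B)\subset F_j$. Now
let $F_i$ be disjoint from $F_j$ and take $x\in F_i$. Then $h_i(\pi(x))>0$ and
$h_i(x)=0$, so \eqref{eq:projection} gives $A_{ij}<0$. Hence $A$ is a
generalized Cartan matrix.

Since $B$ is bounded, there are numbers $c_i>0$ with $\sum c_i\,dh_i=0$. This
is a positive left null vector of $A$, so all the indecomposable blocks of $A$
are affine. If there are $m$ of them, then $\rk A=N-m$. The $n$ facets through
a vertex give a submatrix of finite type, which omits at least one index from
each block. So $n\le N-m$. On the other hand $\rk A\le n$, because $A$ is a
matrix of pairings between vectors and covectors in $\R^n$. Hence
$n=N-m=\rk A$.

The affine embedding $(h_i):\R^n\to\R^N$ sends $a_j$ to the $j$-th column of
$A$. By comparing dimensions, its image is a translate of the column space. So
it is given by equations $\sum_{i\in I_k}c_iy_i=\ell_k$ as in Example
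\ref{ex:alcove}. Evaluating at an interior point of $B$ shows that $\ell_k>0$.
Finally, $Q^\vee\subset\Lambda\subset P^\vee$ by the definition of a root
datum.
\end{proof}

\begin{proposition}\label{prop:simply-connected}
Let $\cG$ be a simply connected proper $1$-shifted symplectic groupoid with
compact orbit space. Then its root orbifold is a compact convex root manifold.
\end{proposition}

\begin{proof}
We may assume that $\cG=\cH(\Gamma)$. Equivariant locally constant sheaves on
$E$ pull back along $q$, and they are recovered by restricting to $E\subset U$.
So $\cE$ is simply connected. In particular the sheaf of all affine functions
is constant. This gives an $\cE$-invariant map $D:E\to\R^n$ which is locally an
affine embedding. The isotropy groups of $\cE$ therefore act trivially on
germs. Hence the orbit space $B$ is a compact connected root manifold, and $D$
descends to it.

Pull back the Euclidean metric by $D$. Then $B$ is a compact length space,
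locally isometric to convex subsets of $\R^n$. Any two points are joined by a
shortest path. This path is locally straight, so $D$ maps it to a segment of
the same length. Thus $D$ is injective with convex image.

It remains to show that $\cB=B$. Locally on $B$, the orbifold $\cB$ is the
quotient by a finite group $F$ acting trivially. So $\cB\to B$ is a gerbe with
locally constant band. Its band is trivial because $H^1(B,\Out F)$ is trivial,
and the gerbe is then trivial because $H^2(B,Z(F))=0$ \cite{Gir}. Hence
$\cB\cong[B/F]$. This is simply connected only if $F=1$.
\end{proof}

\subsection{Twisted conjugation}

Let $K$ be a compact simply connected group with an invariant inner product,
and let $\tau$ be a product of diagram automorphisms of its simple factors. The
conjugation groupoid of $K\rtimes\langle\tau\rangle$ is $1$-shifted symplectic
\cite{AMM,Xu}. Hence so is its open subgroupoid $K\times K\tau\rra K\tau$,
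which is the groupoid of the action $k\cdot x=kx\tau(k)^{-1}$. The $2$-form
involves $k$ only through $k^{-1}dk$. So for any central subgroup $Z$ fixed by
$\tau$, it descends to a groupoid
\[
 \cG(K,\tau,Z)=\big((K/Z)\times K\rra K\big).
\]
This groupoid is compact and simply connected.

Suppose that $K$ is simple of type $X_N$ and that $\tau$ has order $r$. We
recall the structure of the orbits from \cite{Mei,Kn2} and
\cite[Ch.~7--8]{Kac}. The fixed subgroup $T^\tau$ of the maximal torus is
connected. There is an affine root system on $\ft^\tau$ with Cartan matrix
$X_N^{(r)}$, whose linear parts are the nonzero weights of $T^\tau$ on
$\fk_{\mathbb C}$. The exponential map identifies its closed alcove with the
orbit space. The stabilizer of $\exp x$ is connected, with maximal torus
$T^\tau$, and its simple roots are the linear parts of the simple affine roots
vanishing at $x$. Every affine Cartan matrix is some $X_N^{(r)}$.

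\begin{theorem}\label{thm:compact}
Morita classes of simply connected proper $1$-shifted symplectic groupoids with
compact orbit space correspond bijectively to isomorphism classes of triples
$(A,\ell,\Lambda)$ as in Example \ref{ex:alcove}. Every class contains a
groupoid $\cG(K,\tau,Z)$, and its Picard group is the finite group
$\Aut(A,\ell,\Lambda)$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:simply-connected} and \ref{prop:polytope}, the root
orbifold of such a groupoid is some $B(A,\ell,\Lambda)$. By Corollary
\ref{cor:convex}, this determines the Morita class and the Picard group. It
remains to realize every triple by a groupoid $\cG(K,\tau,Z)$.

First let $K$ be simple and $Z=1$, and let $(A,\ell,\Lambda)$ be the triple of
$\cG(K,\tau,1)$. Over the open alcove the isotropy group is $T^\tau$, so
$\Lambda$ is the lattice of this torus. The facets of the root manifold are the
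walls of the alcove. The isotropy group at a generic point of the $i$-th wall
determines the pair $(a_i,a_i^\vee)$ up to sign. So the numbers $|A_{ij}|$
agree with those of $X_N^{(r)}$, and therefore $A=X_N^{(r)}$.

Next we check that $\Lambda=Q^\vee$. Since $K$ is simply connected, $\Lambda$
has a basis given by the sums of the $\tau$-orbits of simple coroots of $K$.
Each of these sums is a simple coroot of the stabilizer $K^\tau$ of the
identity, except for the middle orbit in type $A_{2n}^{(2)}$. In that case the
remaining coroot $a_0^\vee$ is minus the sum of all the simple coroots of $K$.
In all cases the $a_i^\vee$ generate $\Lambda$.

Multiplying the inner product by a positive number multiplies $\omega$, and
hence all the $h_i$, by that number. So every level occurs. By taking products
we realize all the triples $(A,\ell,Q^\vee)$.

Finally, let $Q^\vee\subset\Lambda\subset P^\vee$ and put
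$Z=\Lambda/Q^\vee\subset T^\tau$. All the $a_j$ are trivial on $Z$, and hence
so are all the weights of $T^\tau$ on $\fk_{\mathbb C}$. Thus $Z$ is central in
$K$. Dividing by $Z$ replaces each local model $T^{1*}G_\xi$ by
$T^{1*}(G_\xi/Z)$. This leaves $A$ and $\ell$ unchanged and replaces $Q^\vee$
by $\Lambda$.
\end{proof}

\begin{remark}
If the fundamental group is only assumed to be finite, Theorem
\ref{thm:compact} applies to the universal cover. By \cite{Xu}, Morita
equivalent groupoids have equivalent categories of Hamiltonian spaces. So the
Hamiltonian spaces of any groupoid as in Theorem \ref{thm:compact} correspond
to twisted quasi-Hamiltonian $K$-spaces on which $Z$ acts trivially.
\end{remark}

\subsection{Further examples}

\begin{example}[Generalized Cartan matrices]
Let $A$ be any generalized Cartan matrix. Choose a lattice $\Lambda$, linearly
independent elements $a_i^\vee\in\Lambda$, and elements $a_j\in\Lambda^*$ with
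$\langle a_j,a_i^\vee\rangle=A_{ij}$. Let $B\subset\Lambda^*\otimes\R$ be the
set of points $\xi$ such that $\langle\xi,a_i^\vee\rangle\ge0$ for all $i$, and
such that the indices where equality holds give a submatrix of finite type.
This is a convex root manifold. By Corollary \ref{cor:convex} it defines a
finite-dimensional proper $1$-shifted symplectic groupoid, unique up to Morita
equivalence. For $A$ of finite type this is the cotangent of a compact group.
In general, its isotropy groups are the compact groups attached to the
submatrices of finite type.
\end{example}

\begin{example}[Twists which are invisible on the regular part]
If $B$ is a root manifold of dimension at most two, then $H^2(B,\cK)=0$ by
Theorem \ref{thm:cohomology}. This fails in dimension three. Let
$B=(\R^2/\Z^2)\times[0,1]$, with the standard lattice $\Lambda=\Z^3$ and with
\[
 h_0=1-x_3,\quad a_0=-2\,\partial_3,\qquad h_1=x_3,\quad a_1=2\,\partial_3 .
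\]
This is the root manifold of the conjugation groupoid of $U(1)^2\times SU(2)$,
for a suitable inner product.

Since $B$ is homotopy equivalent to a $2$-torus, $H^3(B,\Aff)=0$. The sequence
$0\to\R\to\Aff\to\Lambda\to0$ shows that $H^2(B,\Aff)$ surjects onto
$H^2(B,\Lambda)=\Z^3$. The map from this group to $H^2(\partial B,\Z)=\Z^2$ is
$(n_1,n_2,n_3)\mapsto(-2n_3,2n_3)$. Hence
\[
 H^2(B,\cK)\cong\Z^2/\Z(-2,2)\cong\Z\oplus\Z/2 .
\]
Automorphisms of $B$ act on $H^2(\partial B,\Z)$ by signed permutations, so
their orbits in $H^2(B,\cK)$ are finite. By Theorem \ref{thm:main} there are
infinitely many Morita classes with root manifold $B$. They all have compact
orbit space and the same isotropy groups. Over the interior $B^\circ$ we have
$H^2(B^\circ,\cK)=H^3(B^\circ,\Aff)=0$, so their regular parts are all Morita
equivalent.
\end{example}

\end{document}
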